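\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\X}{\mathsf X}
\newcommand{\sfd}{\mathsf d}
\newcommand{\mm}{\mathsf m}
\newcommand{\RR}{\mathbb R}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\DD}{\mathbf\Delta}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}}

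\begin{document}
\title[Finiteness of the Ricci measure]{Finiteness of the Ricci measure\\ on non-collapsed RCD spaces without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brena and Gigli proved that the Ricci tensor of an $\RCD(K,N)$ space has a polar decomposition $\Ric=\omega|\Ric|$ whose mass measure is $\sigma$-finite. We show that on non-collapsed spaces without boundary the mass measure is Radon and satisfies
$$|\Ric|(B_r(x))\le C r^{n-2}\qquad\text{for }r\le1,$$
where $C$ depends only on the dimension and on lower bounds for curvature and volume. For smooth manifolds this proves Naber's conjecture, the non-collapsed form of Yau's problem on the integral of the scalar curvature.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
To estimate the mass of a non-negative distribution on $\RR^n$ it suffices to test it with a cut-off function. A tensor on a curved space has to be tested with a frame, and regular frames degenerate where curvature concentrates. This paper deals with that difficulty for the Ricci tensor.

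On an $\RCD(K,N)$ space Gigli \cite{G18} used the Bochner identity to define a measure $\Ric(X,Y)$ for Sobolev vector fields $X,Y$. For finite $N$, Brena and Gigli \cite{BG} proved that
$$\Ric=\omega\,|\Ric|,$$
where $|\Ric|\ll\capa$ is a $\sigma$-finite measure and $\omega$ is a symmetric tensor field of unit norm. Their construction bounds the mass on Borel sets that carry an orthonormal frame. In general it cannot be bounded on balls: on $[0,\infty)$ with the measure $x^{N-1}\dd x$, $1<N\le2$, one has $|\Ric|=(N-1)x^{N-3}\dd x$. Our main result bounds it on balls when the space is non-collapsed and has no boundary, meaning that no tangent cone is a half-space.

\begin{thm*}
Let $n\ge2$ and $v>0$. Let $(\X,\sfd,\mathcal H^n)$ be an $\RCD(-(n-1),n)$ space without boundary, with $\mathcal H^n(B_1(o))\ge v$. Then $|\Ric|$ is a Radon measure and
$$|\Ric|(B_r(x))\le C(n,v)\,r^{n-2}\qquad\text{for every }x\in B_1(o)\text{ and }r\le1 .$$
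\end{thm*}

On a smooth manifold $|\Ric|=|\mathrm{Ric}_g|\,\mathrm{vol}_g$, so the following is a special case.

\begin{cor*}
If $(M^n,g)$ is complete, $\mathrm{Ric}_g\ge-(n-1)g$ and $\mathrm{vol}_g(B_1(o))\ge v$, then
$$\int_{B_1(o)}\big(|\mathrm{Ric}_g|+|\mathrm{Scal}_g|\big)\dd\mathrm{vol}_g\le C(n,v).$$
\end{cor*}

This is \cite[Conjecture 2.18]{Na}, which originates in \cite[Problem 9]{Yau}. The closest earlier results known to us are the following.
\begin{itemize}
\item[i)] Under a lower bound on the \textbf{sectional curvature} the estimate is due to Petrunin \cite{Pe}, and needs no assumption on the volume.
\item[ii)] For \textbf{K\"ahler manifolds}, Liu and Sz\'ekelyhidi \cite{LS} proved it on almost Euclidean balls and in the polarized case. Jiang and Liu \cite{JL} recently proved it for all non-collapsed K\"ahler manifolds.
\item[iii)] For \textbf{general manifolds}, Jiang and Naber bounded $\int|\mathrm{Ric}_g|^s$ for $s<1$, see \cite[Theorem 2.17]{Na}. A proof was later given by Cucinotta and Mondino, see the account in \cite{JL}.
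\end{itemize}

We add some comments on the statement and on the proof.
\begin{itemize}
\item[-] The constant must depend on $v$, by the examples of Xu \cite{Xu}; see also Hao and Zhu \cite{HZ}. Smoothings of $\RR^{n-2}$ times a flat cone show that the exponent $n-2$ is optimal and that no $L^s$ bound holds for $s>1$.
\item[-] We do not treat spaces with boundary. We do not know whether the theorem holds for them.
\item[-] Near a cone singularity a harmonic chart degenerates in two directions. We prove that, at most points in the sense of curvature, the other $n-2$ directions survive at all scales (Section \ref{sec:persist}). It is essential that no lower bound on the size of the singularity is required.
\item[-] The level sets of the surviving functions are surfaces, and their Gauss curvature is a divergence. This bounds the curvature wherever these functions are non-degenerate (Section \ref{sec:slices}). The two facts are combined by induction on scales.
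\item[-] Several ideas are borrowed. Splitting maps go back to \cite{CC}, and Lemma \ref{transf} is a form of the transformation theorem of \cite{CN,CJN}. Lemma \ref{cone}, Proposition \ref{average} and the necks of Section \ref{sec:sing} are modelled on the sharp cone splitting, non-degeneration and neck theorems of Cheeger, Jiang and Naber \cite{CJN}. The induction on the density follows \cite{NV,CJN}. Gauss--Bonnet on level sets of harmonic maps was used in \cite{CCT,St}, and the monotonicity formula in Lemma \ref{bianchi} is that of generalized varifolds \cite{AS}. We prove the versions we need, since \cite{CJN} concerns smooth manifolds and singularities of a fixed size.
\end{itemize}

\section{Preliminaries}
\subsection{RCD spaces}
By scaling and covering, it is enough to prove $|\Ric|(B_{1/2}(o))\le C$ when $(\X,\sfd,\mm)$, with $\mm=\mathcal H^n$, is an $\RCD(-1,n)$ space without boundary and $\mm(B_1(o))\ge v$. We work in this setting, with balls centred in $B_3(o)$. The constants $C,c$, and those implicit in $\lesssim$ and $\approx$, depend only on $n,v$; other dependences are shown by subscripts.

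We write $r_B$ for the radius of $B$, $\lambda B$ for the concentric ball of radius $\lambda r_B$, and $r_j=2^{-j}$. The balls $B^j_x=B_{r_j}(x)$ are called \emph{dyadic}. A family of balls is \emph{separated} if their doubles are disjoint. By Vitali's argument, every family of dyadic balls has a separated subfamily such that each ball of the family is centred in $4B$ for a selected ball $B$ that is at least as large.

Let $\theta(x,r)$ be the ratio between $\mm(B_r(x))$ and the volume of the $r$-ball in the model space. It is at most $1$, non-increasing in $r$, and bounded below for bounded $r$. We use the following known facts.
\begin{enumerate}[label=(\alph*)]
\item Laplacian comparison holds \cite{G15} and good cut-off functions exist \cite{MN}. The Sobolev--Poincar\'e inequalities hold on balls \cite{HK}. So do the Harnack inequality and, on small balls, the Euclidean bounds for Dirichlet Green functions \cite{BM}. The truncation argument of \cite{BoGa} needs only the Sobolev inequality and gives, for small $r=r_B$ and $f\in H^{1,2}_0(B)$,
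\begin{equation}\label{L1}
\fint_B\big(|f|+r|\nabla f|\big)\dd\mm\lesssim r^{2-n}|\DD f|(B).
\end{equation}
\item The tangent module has dimension $n$ and $\Delta f=\tr\Hess f$ \cite{DPG18,Han}. If $\Delta f$ is constant on an open set, then $f$ satisfies the interior gradient estimate there \cite{Ji}, and $\frac12\DD|\nabla f|^2\ge(|\Hess f|^2-|\nabla f|^2)\mm$ \cite{G18}.
\item Sequences of such spaces, possibly blown up, subconverge to non-collapsed spaces, with convergence of the measures \cite{DPG18}. The limits have no boundary \cite[Theorem 1.6]{BNS}. An $\RCD(0,n)$ limit is a metric cone at each point where the volume ratio is constant \cite{DPG16}, and is $\RR^n$ if that ratio is $1$. In such a limit, $k$ harmonic functions on larger and larger balls, whose Gram matrices tend to $I$ in $L^1_{\rm loc}$, converge to the coordinates of a factor $\RR^k$. Conversely, on a ball where the limit is Euclidean, affine functions are locally uniform limits of harmonic functions, with convergence of the Gram matrices in $L^1_{\rm loc}$ \cite{AH,BPS}.
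\item There are a $\sigma$-finite measure $|\Ric|\ll\capa$ and a symmetric $\omega$ with $|\omega|=1$ such that $\Ric(X,Y)=\omega\cdot(X\otimes Y)|\Ric|$ for $X,Y\in H^{1,2}_{\rm H}(T\X)$. The tensor measure $\omega|\Ric|+\mathrm g\,\mm$ is non-negative, and the capacitary tangent module has dimension at most $n$ \cite{BG}.
\end{enumerate}

\subsection{Harmonic charts}
Fix $p=2-\frac1{n+1}$ and $p^*=\frac{np}{n-p}$, so that $\frac1p+\frac1{p^*}<1$. For a harmonic function $f$ put
\begin{equation}\label{nu}
\nu_f=\tfrac12\DD|\nabla f|^2+2|\nabla f|^2\mm\ \ge\ \big(|\Hess f|^2+|\nabla f|^2\big)\mm .
\end{equation}
This is a non-negative quadratic form in $f$, with values in measures. On a ball $B$ of radius $r\le1$ put
$$[f]_B=\fint_B|\nabla f|^2,\qquad D_B(f)=r^{2-n}\nu_f(B),\qquad W_B(f)=r^2\Big(\fint_B|\Hess f|^p\Big)^{2/p}.$$
Facts (a) and (b), with the Sobolev--Poincar\'e inequality applied to $|\nabla f|$, give for $\lambda<1$
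\begin{gather}
\sup_{\lambda B}|\nabla f|^2+D_{\lambda B}(f)\le C_\lambda[f]_B,\qquad r^2[f]_B+W_B(f)\lesssim D_B(f),\label{basic}\\
\Big(\fint_B\big||\nabla f|-[f]_B^{1/2}\big|^{p^*}\Big)^{2/p^*}\lesssim W_B(f).\label{poinc}
\end{gather}

For a tuple $u$ of harmonic functions, $\nu_u$, $D_B(u)$ and $W_B(u)$ are sums over the components. We write $G(u)=(\nabla u_a\cdot\nabla u_b)_{a,b}$, $h=G(u)-I$ and $G_B(u)=\fint_BG(u)$. If $G_B(u)$ is invertible, $N_B(u)$ is the maximum of $D_B(f)/[f]_B$ over the span of $u$. A $k$-tuple with $G_B(u)=I$ is a \emph{$k$-chart} on $B$.

By \eqref{poinc}, for a chart with $D_B(u)\le1$ the $L^{p^*}$ average of $h$ on $\frac34B$ is $\lesssim W_B(u)^{1/2}$. Also by \eqref{poinc}, if $B'\subset B$ and $r_{B'}\ge\kappa r_B$, then $G_{B'}(u)$ and $G_B(u)$ agree up to a factor $1+C_\kappa N_B(u)^{1/2}$, provided this is close to $1$. We use this repeatedly to pass between comparable balls.

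\begin{defn}
Let $E_k(B)$ be the minimum of $1$ and of the infimum of $D_B(u)$ over all $k$-charts on $B$. Put $E_0=0$, $E=E_n$ and
$$e(B)=\max\{2^{-k}E(2^kB):k\ge0,\ 2^kr_B\le1\},\qquad M(B)=r_B^{n-2}E(B).$$
We call $M(B)$ the \emph{weight} of $B$. A dyadic ball is a \emph{record} if $e(B)=E(B)$. A ball $B$ is \emph{$\eps$-regular} if $e(B_s(y))\le\eps$ and $\theta(y,s)\ge1-\eps$ for all $y\in B$ and $s\le r_B$.
\end{defn}

We have $E(B)\gtrsim r_B^2$ and $e(B)\gtrsim r_B$. If $B'\subset B$ and $r_{B'}\ge\kappa r_B$, then $E(B')\le C_\kappa E(B)$. Hence $e(B)\approx e(B')$ for nearby balls of comparable radii. By (c), for every $\eps$ there is $\delta$ such that $B_r(x)$ is $\eps$-regular if $e(B_r(x))\le\delta$, and also if $r\le\delta^2$ and $\theta(x,r/\delta)\ge1-\delta$.

When the centre $x$ is fixed we write $B^j=B^j_x$, $e_j=e(B^j)$ and $\tau(a,b)=\sum_{a\le j<b}e_j$. Since $e_j=\max\{E(B^j),e_{j-1}/2\}$,
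\begin{equation}\label{records}
\tau(a,b)\le e_{a-1}+2\sum_{a\le j<b,\ B^j\text{ record}}e_j .
\end{equation}
In proofs we often rescale a ball of radius $r$ to radius $1$. The zero order terms in \eqref{nu} then acquire a factor $r^2$.

\begin{lem}\label{linear}
Let $u$ be an $n$-chart on $B$ with $D_B(u)\le1$, and let $f$ be harmonic on $B$.
\begin{enumerate}[label=\roman*)]
\item There is $a\in\RR^n$ with $[f-a\cdot u]_{B/2}\lesssim W_B(f)+W_B(u)[f]_B$.
\item If $\kappa\le\frac14$ and $D_B(u)\le\eps(\kappa)$, there is $a\in\RR^n$ with $[f-a\cdot u]_{\kappa B}\lesssim\kappa^2[f]_B$.
\end{enumerate}
In both cases $a$ is linear in $f$ and $|a|^2\lesssim[f]_B$.
\end{lem}
\begin{proof}
Let $r_B=[f]_B=1$ and $b=(\nabla f\cdot\nabla u_l)_l$. The $\nabla u_l$ are a well-conditioned basis where $|h|\le\frac12$, and all gradients are bounded on $B/2$. So for $|a|\lesssim1$ we have $|\nabla(f-a\cdot u)|\lesssim|b-a|+|h|$ on $B/2$.

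For i), take $a=\fint_{B/2}b$ and use $|\nabla b|\lesssim|\Hess f|+|\Hess u|$ and $p^*>2$. For ii), the Cauchy--Schwarz inequality for $\nu$ gives $|\DD b|(B/2)\lesssim D_B(u)^{1/2}$. By \eqref{L1} and boundedness, $b$ is close in $L^2$ to its harmonic replacement $\bar b$ in $B/2$. Take for $a$ the value of $\bar b$ at the centre, so that $|\bar b-a|\lesssim\kappa$ on $\kappa B$.
\end{proof}

\begin{lem}\label{transf}
There is $\eps_0>0$ such that the following holds for every tuple $u$ of at most $n$ harmonic functions on $B$.
\begin{enumerate}[label=\roman*)]
\item If $N_B(u)\le\eps_0$ and $E(2^{-i}B)\le\eps_0$ for $0\le i\le k$, then
$$N_{2^{-k}B}(u)\lesssim2^{-k}N_B(u)+e(2^{-k}B).$$
\item Let $q<\infty$ and $\eps\le\eps(q)$. If $B$ is $\eps$-regular and $u$ is a chart with $N_B(u)\le\eps$, then $\fint_{B/2}(\det G(u))^{-q}\le C_q$.
\end{enumerate}
\end{lem}
\begin{proof}
i) Let $f$ be in the span of $u$ and let $\tilde u$ be an $n$-chart with $D_B(\tilde u)\le2E(B)$. Apply Lemma \ref{linear} i) to $f$, and then ii) to the remainder on $B/2$. We get $f=a\cdot\tilde u+f'$ with $|a|^2\lesssim[f]_B$ and $[f']_{2\kappa B}\lesssim\kappa^2(D_B(f)+E(B)[f]_B)$. By \eqref{basic},
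$$N_{\kappa B}(u)\le C\kappa^2N_B(u)+C_\kappa E(B).$$
Fix a dyadic $\kappa$ with $C\kappa^2\le\kappa^{3/2}$ and iterate, using $E(\kappa^{-i}B')\le\kappa^{-i}e(B')$.

ii) By i), $N_{B'}(u)\lesssim\eps$ on all balls centred in $B/2$ of radius at most $r_B/4$. Let $U_l$ be the set of $x\in B/2$ such that $\det G_{B^j_x}(u)<4^{-l}$ for some $r_j\le r_B/100$. For $l\ge1$, cover $U_{l+1}$ by the fivefold enlargements of disjoint balls, each maximal among the concentric dyadic balls with $\det G_{B'}(u)<4^{-l}$. The intersections of these balls with $B/2$ lie in $U_{l-1}$. By \eqref{poinc} and the weak maximal inequality, $U_{l+1}$ fills a fraction $O(\eps^{1/2})$ of each enlargement. So $\mm(U_{l+1})\le C\eps^{1/2}\mm(U_{l-1})$, and the claim follows by Lebesgue differentiation.
\end{proof}

The next lemma gives charts whose Hessian is small in $L^p$, although not in $L^2$.

\begin{lem}\label{improved}
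Let $k\ge3$ and $e(B)\le\eps(k)$. There is an $n$-chart $u$ on $B$ with
$$W_B(u)\lesssim2^{-4k}E(2^kB),\qquad D_B(u)\lesssim e(B).$$
\end{lem}
\begin{proof}
Rescale $2^kB$ to $B_1$, and put $\kappa=2^{-k}$ and $E=E(B_1)$. Take an $n$-chart $u$ on $B_1$ that vanishes at the centre and has $D_{B_1}(u)\le2E$. Let $\bar h$ be the harmonic replacement of $h$ in $B_{3/4}$. Then $\nabla(h-\bar h)$ is $O(E)$ in $L^1$ by \eqref{L1}, and $O(E^{1/2})$ in $L^2$. Hence it is $o(E^{1/2})$ in $L^p$ as $E\to0$.

By Lemma \ref{linear} ii) applied to $\bar h$, each $\nabla h_{ab}$ is a constant combination of the $\nabla u_c$, up to an error whose $L^p$ average on $B_\kappa$ is $O(\kappa E^{1/2})$. Now
$$\Gamma^a_{bc}:=\Hess u_a(\nabla u_b,\nabla u_c)=\tfrac12\big(\nabla u_b\cdot\nabla h_{ac}+\nabla u_c\cdot\nabla h_{ab}-\nabla u_a\cdot\nabla h_{bc}\big),$$
and $|h||\Hess u|$ is $o(E^{1/2})$ in $L^p(B_{1/2})$. So there are constants $A^a_{bc}=O(E^{1/2})$, symmetric in $b,c$, such that $\Hess u_a=\sum A^a_{bc}\nabla u_b\otimes\nabla u_c$ up to an error of the same kind. As $\tr\Hess u_a=0$, we may take each $A^a$ traceless.

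Put $Q_a=\frac12\sum A^a_{bc}u_bu_c$. Both $\Delta Q_a=\sum A^a_{bc}h_{bc}$ and $\Hess Q_a-\sum A^a_{bc}\nabla u_b\otimes\nabla u_c$ are $O(E)$ in $L^2(B_{3/4})$. The harmonic replacement $\bar Q_a$ in $B_{3/4}$ therefore has $\Hess(Q_a-\bar Q_a)=O(E)$ in $L^2(B_{1/2})$, by Bochner's inequality. The map $u-\bar Q$ has Gram matrix close to $I$, and satisfies $W_{B_\kappa}\lesssim\kappa^4E$ and $D_{B_{1/2}}\lesssim E$. Normalize it on $B_\kappa$. The second estimate follows from Lemma \ref{transf} i).
\end{proof}

\subsection{The linearized Bianchi identity}
\begin{lem}\label{bianchi}
\begin{enumerate}[label=\roman*)]
\item For every ball $B$ and $k\ge0$ we have $e(2^{-k}B)\lesssim2^{k/2}e(B)$.
\item There is $k_0=k_0(n,v)\ge1$ such that $E_{n-1}(2^{k_0}B)\gtrsim E(B)$ for every record $B$ with $r_B\le4^{-k_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{Step 1.} Consider balls $B_l$, in possibly different spaces, with $\epsilon_l=e(B_l)\to0$, and rescale them to radius $1$. Apply Lemma \ref{improved} to $R_lB_l$ with $2^k\ge R_l^{n+1}$, where $R_l\to\infty$ slowly, and then Lemma \ref{transf} i). We get harmonic maps $u=u^l$ such that, for each fixed $s\ge1$,
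$$D_{sB_l}(u)\lesssim s\epsilon_l,\qquad \|h\|^2_{L^{p^*}(sB_l)}+\|\Hess u\|^2_{L^p(sB_l)}=o(\epsilon_l).$$
By (c) we may assume that the spaces converge to $\RR^n$ and $u$ to the identity. Let $\nu_{ab}$ be the polarization of $\nu$ at $(u_a,u_b)$. The measures $\epsilon_l^{-1}\nu_{ab}$ subconverge to a non-negative matrix measure $\bar\nu$, whose trace $\mu$ satisfies $\mu(B_s)\lesssim s^{n-1}$ for $s\ge1$. We claim that, summing over repeated indices,
\begin{equation}\label{bia}
\int\partial_aY_b\dd\bar\nu_{ab}=\frac12\int\dive Y\dd\mu\qquad\text{for every }Y\in C_c^\infty(\RR^n;\RR^n).
\end{equation}

Write $\simeq$ for equality up to $o(\epsilon_l)$. The zero order terms in \eqref{nu} are negligible, because $e(B)\gtrsim r_B$. For $\psi\in C_c^\infty(\RR^n)$ we have $\Delta(\psi(u))=(\partial_{cd}\psi)(u)G_{cd}$, and hence
$$2\int\psi(u)\dd\nu_{ab}\simeq\int(\Delta\psi)(u)h_{ab},\qquad\int(\partial_a\psi)(u)h_{bc}\simeq-\int\psi(u)\big(\Gamma^b_{ac}+\Gamma^c_{ab}\big).$$
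With $Z=(\Delta Y)(u)$ it follows that
$$2\int(\partial_aY_b)(u)\dd\nu_{ab}\simeq-\int Z_b\big(\Gamma^a_{ab}+\Gamma^b_{aa}\big),\qquad\int(\dive Y)(u)\dd\nu_{aa}\simeq-\int Z_b\Gamma^a_{ab}.$$
Since $\tr\Hess u_b=0$, we have $|\Gamma^b_{aa}|\lesssim|h||\Hess u|$. This proves \eqref{bia}.

\step2 Take $Y=\psi(|y|)y$ in \eqref{bia}, with $\psi'\le0$. As $\bar\nu\ge0$, we get $\int((n-2)\psi+|y|\psi')\dd\mu\le0$. So $s^{2-n}\mu(B_s)$ is non-decreasing, and $\limsup_lE(sB_l)/\epsilon_l\le C$ for every $s\le1$. Arguing by contradiction, there is $C_1$ such that, for every $k$, we have $e(2^{-k}B)\le C_1e(B)$ whenever $e(B)\le\eps(k)$. Fix $k$ with $2^{k/2}\ge C_1$ and iterate until $e$ exceeds $\eps(k)$; from then on use $e\le1$. This gives i).

\step3 Suppose that ii) fails. Then there are records $B_l$ of radius at most $4^{-l}$ and $(n-1)$-charts $f_l$ on $2^lB_l$ such that $D_{sB_l}(f_l)=o(E(B_l))$ and $G_{sB_l}(f_l)\to I$ for each fixed $s$. After rescaling, the limit splits $\RR^{n-1}$. It has Euclidean volume growth and no boundary, so it is $\RR^n$. Thus $\epsilon_l=E(B_l)\to0$, Step 1 applies, and $\mu(\overline B_1)\ge1$.

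By Lemma \ref{linear} i) and \eqref{basic}, $D_{sB_l}(f_l-a_lu)=o(\epsilon_l)$ for matrices $a_l$ with asymptotically orthonormal rows. So $\bar\nu$ vanishes on a hyperplane, that is, $\bar\nu=z\otimes z\,\mu$ for a constant unit vector $z$. Then \eqref{bia} reads $(2z\otimes z-I)\nabla\mu=0$, so $\mu$ is a non-zero multiple of Lebesgue measure. This contradicts $\mu(B_s)\lesssim s^{n-1}$.
\end{proof}

\subsection{Volume drop and splitting}
Put $P(x,r)=\theta(x,4r)-\theta(x,8r)+r^2$. Its sum over dyadic radii telescopes.

\begin{lem}\label{cone}
Let $\kappa\in(0,1)$ and $Z\subset B$, and assume $P(x,r_B)\le t$ for all $x\in Z$. Then either $E_{n-2}(B)\le C_\kappa t$, or $Z$ is covered by $C\kappa^{3-n}$ balls of radius $\kappa r_B$ centred in $Z$.
\end{lem}
\begin{proof}
We may assume that $n\ge3$ and that $t$ is small depending on $\kappa$. Rescale $r=r_B$ to $1$. For $x\in Z$ let $d=\sfd(x,\cdot)$. The measure $(n+Cr^2)\mm-\DD(d^2/2)$ is non-negative on $B_8(x)$. Test it with $\psi(d)$, where $\psi$ decreases from $1$ to $0$ on $[4,8]$. Since
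$$\int\big(n\psi(d)+d\,\psi'(d)\big)\dd\mm=\int\psi'(s)s^{n+1}\dd\big(s^{-n}\mm(B_s(x))\big),$$
its mass on $B_4(x)$ is $\lesssim t$.

Let $q_x$ solve $\Delta q_x=n$ in $B_4(x)$ with the boundary values of $d^2/2$. By \eqref{L1}, $\|q_x-d^2/2\|_{W^{1,1}}\lesssim t$. As $\nabla q_x$ is bounded in the interior, $|\nabla q_x|^2-2q_x$ is $O(t)$ in $L^1(B_{7/2}(x))$. Testing with a good cut-off, the non-negative measure $\frac12\DD|\nabla q_x|^2+(2r^2|\nabla q_x|^2-n)\mm$ has mass $\lesssim t$ on $2B$. For $x,y\in Z$, the parallelogram identity and the Bochner inequality for $q_x+q_y$, in which $|\Hess|^2\ge4n$, now give
$$D_{2B}(q_x-q_y)\lesssim t .$$

By \eqref{poinc}, $|\nabla(q_x-q_y)|$ is within $C\sqrt t$ of a constant in $L^2(2B)$. On $B_s(y)$ it is within $2s+C_st$ of $\sfd(x,y)$ on average. Taking $s$ small, we see that $x\mapsto q_x$ is an isometry of $Z$ into the Hilbert seminorm $[\,\cdot\,]_{2B}^{1/2}$, up to an additive error $\kappa/10$.

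If the image is within $\kappa/10$ of an affine space of dimension $n-3$, the second alternative holds. Otherwise choose $x_0,\dots,x_{n-2}\in Z$ such that each image is at distance at least $\kappa/10$ from the affine span of the preceding ones. Orthonormalizing the functions $q_{x_i}-q_{x_0}$ gives the first alternative.
\end{proof}

\subsection{Monotone quadratic forms}
\begin{lem}\label{forms}
Fix $x$. For $j\ge C$ there are quadratic forms $g_j$ on the harmonic functions on $B^{j-1}$ such that
\begin{equation}\label{gj}
[f]_{B^{j+1}}\lesssim g_j(f)\lesssim[f]_{B^{j-1}},\qquad D_{B^{j+1}}(f)\lesssim g_j(f)-g_{j+1}(f)\lesssim D_{B^j}(f).
\end{equation}
\end{lem}
\begin{proof}
On a ball of small fixed radius about $x$ there is $\psi$ with $\Delta\psi+4\psi=0$ and $1\le\psi\le2$. Let $L=\dive(\psi^2\nabla\,\cdot\,)$, so that $L(|\nabla f|^2/\psi)=2\psi\nu_f$. Define $g_j(f)$ as the value at $x$ of the $L$-harmonic replacement of $|\nabla f|^2/\psi$ in $B^j$. The first pair of inequalities follows from the Harnack inequality, the maximum principle and \eqref{basic}.

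If $\mathsf G_j$ is the Green function of $-L$ in $B^j$ with pole $x$, then $g_j(f)-g_{j+1}(f)=2\int(\mathsf G_j-\mathsf G_{j+1})\psi\dd\nu_f$. The kernel is non-negative, $\lesssim r_j^{2-n}$ on $B^j$, and $\gtrsim r_j^{2-n}$ on $B^{j+1}$. This gives the second pair.
\end{proof}

Suppose that $N_{B^{a-1}}(u)\lesssim e_{a-1}$ and that all the $e_j$ with $j\ge a-1$ are small. Lemma \ref{transf} i) gives $N_{B^j}(u)\lesssim e_j$. On the span of $u$ we then have $g_j\approx[\,\cdot\,]_{B^j}$ and $g_{j+1}\ge(1-Ce_j)g_j$. Therefore
\begin{equation}\label{gram}
\exp(-C\tau(i,j))\,G_{B^i}(u)\lesssim G_{B^j}(u)\lesssim G_{B^i}(u)\qquad\text{for }a\le i\le j .
\end{equation}

\section{Main Part}
\subsection{Persistence of \texorpdfstring{$n-2$}{n-2} directions}\label{sec:persist}
We use $\tau$ as a time variable along the scales at a point. Fix $x$ and integers $k\ge0$ and $J\ge j_0\ge C$. Let $T=T(n,v)\ge3$ be the constant chosen in Step 1 below. For $j_0\le i\le J$ let $i^*$ be the largest index in $[i,J]$ with $\tau(i,i^*)\le5T$.

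Let $\delta_i$ be the infimum of the $\delta\in[0,1]$ for which there is an $(n-2)$-dimensional space $V$ of harmonic functions on $B^{i-1}$ such that, on $V$, the form $g_i$ is positive definite and $g_{i^*}\ge(1-\delta)g_i$. If there is no such space, put $\delta_i=1$. Define
$$\mathcal E=\sum_{j_0\le i\le J-k,\ B^i\text{ record}}e_i\delta_i .$$
When $\mathcal E$ is small, the next lemma shows that a gradient that survives for a bounded time survives down to the scale $r_J$.

\begin{lem}\label{contract}
For $j_0\le a\le J$ and every harmonic function $f$ on $B^{a-1}$,
$$g_a(f)-g_J(f)\le C_k\big(g_a(f)-g_{a^*}(f)+\mathcal E\,g_a(f)\big).$$
\end{lem}
\begin{proof}
\textbf{Step 1.} Let $U$ be an $(n-1)$-dimensional space of harmonic functions on $B^{j-1}$ on which $g_{j+2}$ is positive definite. By the definition of $E_{n-1}$ and \eqref{gj}, some non-zero $f'\in U$ has
$$g_j(f')-g_{j+2}(f')\gtrsim E_{n-1}(B^{j+1})\,g_{j+2}(f').$$
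Since $g_j\ge g_{j+2}$, we get $\det g_j|_U\ge(1+cE_{n-1}(B^{j+1}))\det g_{j+2}|_U$. Combine this with Lemma \ref{bianchi} ii) and \eqref{records}, using indices of one parity. For $T$ large we obtain, for every $(n-1)$-dimensional space $U$ of harmonic functions on $B^{b-1}$,
\begin{equation}\label{det}
\det g_{b'}|_U\le\tfrac1{100}\det g_b|_U\qquad\text{if }\tau(b,b')\ge T .
\end{equation}

\step2 Put $b_0=a$. Let $b_{l+1}$ be the first index with $\tau(b_l,b_{l+1})\ge T$, or $J$ if there is none before $J$. Put $\alpha_l=g_{b_l}(f)-g_{b_{l+1}}(f)$, and let $\mathcal E_l$ be the part of $\mathcal E$ with indices in $[b_l,b_{l+1})$. We claim that
\begin{equation}\label{rec}
\alpha_{l+1}\le\tfrac12\alpha_l+C\mathcal E_{l-1}g_a(f)\qquad\text{if }l\ge1,\ b_l\le J-k,\ b_{l+1}<J .
\end{equation}
By \eqref{records} there is $i\in[b_{l-1},b_l)$ with $\delta_i\le\mathcal E_{l-1}$, and $i^*\ge b_{l+2}$. The claim is trivial unless $\delta_i$ is small. Write $g,g',g''$ for the forms with indices $b_l,b_{l+1},b_{l+2}$. For $\delta$ slightly larger than $\delta_i$, take $V$ with $g''\ge(1-\delta)g$ on $V$. Write $f=\ell+f'$ with $\ell\in V$ and $f'$ orthogonal to $V$ for $g$.

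If $g(f')>0$, then \eqref{det} on $V\oplus\RR f'$ shows that the squared $g'$-distance of $f'$ from $V$ is at most $\frac1{50}g(f')$. For $\ell'\in V$, the Cauchy--Schwarz inequality for $g-g'\ge0$ gives $g'(f',\ell')^2\le\delta\,g(f')g(\ell')$. Hence $g'(f')\le\frac19g(f')$, which also holds if $g(f')=0$. So $(g'-g'')(f')\le\frac18(g-g')(f')$, and
$$\alpha_{l+1}\le2(g'-g'')(f')+2\delta g(f)\le\tfrac14(g-g')(f')+2\delta g(f)\le\tfrac12\alpha_l+3\delta g(f).$$

\step3 We have $\alpha_0+\alpha_1\le g_a(f)-g_{a^*}(f)$. Summing \eqref{rec} proves the lemma up to an index that is either $J$ or larger than $\max\{a,J-k\}$. By \eqref{gj}, each of the remaining increments $g_j(f)-g_{j+1}(f)$ is at most $C$ times the preceding one.
\end{proof}

We now show that $\mathcal E$ is small at most points. Let $\sigma$ be a finite sum of weighted Dirac masses, with repetitions allowed, and attach an integer $J(x)\ge j_0$ to each atom $x$. Let $\sigma_j$ be the part of $\sigma$ with $J(x)\ge j$. Call the balls $B^j_x$ with $j_0\le j\le J(x)$ \emph{active}. Let $\mathcal E(x)$ be defined as above with $J=J(x)$.

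\begin{prop}\label{average}
For every $\Lambda\ge1$ there are $k$ and $C_\Lambda$ with the following property. Assume that, for some $M_0,\eps>0$:
\begin{enumerate}[label=\rm(H\arabic*)]
\item $\sigma(\X)\le\Lambda M_0$, and every separated family of active records has total weight at most $\Lambda M_0$;
\item $\sigma_j(B^j_y)\le\Lambda e(B^j_y)r_j^{n-2}$ for all $y$ and all $j\ge j_0$;
\item $\sum_{j=j_0}^{J(x)}P(x,4r_j)\le\eps$ for every atom $x$.
\end{enumerate}
Then $\mathcal E(x)\le C_\Lambda\eps$ outside a set of atoms of mass at most $M_0/2$.
\end{prop}
\begin{proof}
We may assume $n\ge3$, as $\delta_i=0$ otherwise.

\step1 Put $\eta=1/(4\Lambda)$. Discard the atom $x$ if some record $B=B^i_x$ with $j_0\le i\le J(x)-k$ has $\sigma_{i+k}(4B)<\eta M(B)$. Apply Vitali's argument to these balls. Each discarded atom is counted in $\sigma_{i+k}(4B)$ for a selected $B$ of radius $r_i$. By (H1), the discarded mass is at most $M_0/4$.

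\step2 Let $B=B^i_x$ be a record with $j_0\le i\le J(x)-k$, where $x$ has not been discarded. Put
$$t=\frac2{\eta M(B)}\int_{4B}P(y,4r_i)\dd\sigma_{i+k}(y).$$
The atoms $y\in4B$ of $\sigma_{i+k}$ with $P(y,4r_i)\le t$ have mass at least $\eta M(B)/2$. On the other hand, by (H2) and Lemma \ref{bianchi} i), any $C2^{k(n-3)}$ balls of radius $r_{i+k}$ centred in $4B$ carry $\sigma_{i+k}$-mass at most $C\Lambda2^{-k/2}M(B)$. For $k$ large in terms of $\Lambda$, Lemma \ref{cone} therefore gives $E_{n-2}(4B)\le C_\Lambda t$.

\step3 We claim that
\begin{equation}\label{pot}
\int_B\delta_i\dd\sigma_{i+k}\lesssim\Lambda r_i^{n-2}E_{n-2}(4B).
\end{equation}
This follows from (H2) unless $E_{n-2}(4B)$ is small. In that case take an $(n-2)$-chart $\ell$ on $4B$ with $D_{4B}(\ell)\le2E_{n-2}(4B)$. By \eqref{gj}, $\delta_i(z)\lesssim\sum_{i\le j<i^*(z)}D_{B^j_z}(\ell)$ for $z\in B$. So the integral in \eqref{pot} is at most
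$$C\int_{4B}\sum_{j\ge i}r_j^{2-n}\sigma_{i+k}\big(\{z\in B^j_y:j<i^*(z)\}\big)\dd\nu_\ell(y).$$
Fix $y$. Let $j_1$ be the last index whose set is non-empty, and let $z$ belong to that set. For $j\le j_1$ we have $e(B^j_y)\lesssim e(B^j_z)$. By (H2) the inner sum is $\lesssim\Lambda\sum_{i\le j\le j_1}e(B^j_z)\le5T\Lambda$. This proves \eqref{pot}.

\step4 Since $e(B^i_z)\lesssim E(B)$ for $z\in B$, Steps 2 and 3 give
$$\int_Be_i\delta_i\dd\sigma_{i+k}\le C_\Lambda\int_{4B}P(y,4r_i)\dd\sigma_{i+k}(y).$$
For each $i$, sum over a family of balls as in Step 2 that has bounded overlap and covers all their centres. Then sum over $i$. By (H3) and (H1), the integral of $\mathcal E$ over the atoms that were not discarded is at most $C_\Lambda\eps M_0$. Chebyshev's inequality concludes the proof.
\end{proof}

\subsection{The curvature of the slices}\label{sec:slices}
Let $\phi$ be an $(n-2)$-tuple of harmonic functions and $w=\sqrt{\det G(\phi)}$; if $n=2$, then $w=1$. Where $w>0$, let $\Pi$ be the orthogonal projection onto the plane orthogonal to the $\nabla\phi_i$. Let $\xi$ be a finite combination, with Lipschitz coefficients, of fields $\Pi\nabla\zeta$ with $\zeta$ harmonic. Put
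\begin{gather*}
\mathcal A_\xi=\frac{\Pi\nabla_\xi\xi-\tr(\Pi\nabla\xi)\,\xi}{|\xi|^2},\qquad H=-\sum_{i,j}(G(\phi)^{-1})_{ij}\tr(\Pi\Hess\phi_i)\nabla\phi_j,\\
\mathcal C_\xi=2w\mathcal A_\xi+(I+\Pi)\nabla w+wH,\qquad\KK_\xi(\chi)=-\int\nabla\chi\cdot\mathcal C_\xi\dd\mm,
\end{gather*}
for Lipschitz $\chi$ with compact support. In the smooth case $\dive(w\mathcal A_\xi)$ is $w$ times the Gauss curvature of the level sets of $\phi$, and $H$ is their mean curvature vector. We shall not need this interpretation.

Derivatives are computed a.e.\ by the Leibniz and chain rules. The field $\mathcal C_\xi$ is affine in the Hessians of the functions involved, with coefficients bounded by a fixed negative power of $w|\xi|$. We fix a large $q=q(n)$ and consider only the case in which $w^{-1}$ and $|\xi|^{-1}$ are in $L^q$ near the support of $\chi$.

For $\xi=\Pi\nabla\zeta$ we write $\KK_\zeta$. In this case $w^2|\xi|^2=\det G(\phi,\zeta)$, so Lemma \ref{transf} ii) provides the integrability. Replacing $\phi$ by $S\phi$ multiplies $\KK_\zeta$ by $|\det S|$. Replacing $\zeta$ by $\lambda\zeta+a\cdot\phi$, with $\lambda\ne0$, leaves it unchanged.

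For bounded Sobolev fields put $\dive(Y\wedge Z)=(\dive Y)Z-(\dive Z)Y+[Y,Z]$. Integration by parts gives
\begin{equation}\label{stokes}
\int\nabla\chi\cdot\dive(Y\wedge Z)\dd\mm=0,
\end{equation}
first for test functions $\chi$ and then, by density, for Lipschitz ones.

\begin{lem}\label{homotopy}
Let $\xi_s=(1-s)\xi_0+s\xi_1$. If $|\xi_s|^{-1}$ is bounded in $L^q$ near the support of $\chi$, uniformly for $s\in[0,1]$, then $\KK_{\xi_0}(\chi)=\KK_{\xi_1}(\chi)$.
\end{lem}
\begin{proof}
By Fubini's theorem, at a.e.\ point $\xi_s\neq0$ for all $s$. Put $\mathsf t=\xi_s/|\xi_s|$, $\dot{\mathsf t}=\partial_s\mathsf t$ and $\dive'Y=\tr(\Pi\nabla Y)$, so that $\mathcal A_{\xi_s}=\Pi\nabla_{\mathsf t}\mathsf t-(\dive'\mathsf t)\mathsf t$. For fields $Y,Z$ in the range of $\Pi$, differentiating $Y\cdot\nabla\phi_i=Z\cdot\nabla\phi_i=0$ gives $\dive(wY)=w\dive'Y$ and $\Pi[Y,Z]=[Y,Z]$. As $\Pi$ has rank two, $\Pi\nabla_{\dot{\mathsf t}}\mathsf t=(\dive'\mathsf t)\dot{\mathsf t}$. Therefore
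$$\partial_s(w\mathcal A_{\xi_s})=w\big((\dive'\mathsf t)\dot{\mathsf t}-(\dive'\dot{\mathsf t})\mathsf t+[\mathsf t,\dot{\mathsf t}]\big)=\dive(w\mathsf t\wedge\dot{\mathsf t}).$$
Apply \eqref{stokes} after multiplying the fields by a cut-off function of $w^2|\xi_s|^2$. The $L^q$ bounds allow us to remove the cut-off and to integrate in $s$.
\end{proof}

\begin{lem}\label{linearK}
Let $\eps$ be small, $4B$ be $\eps$-regular, and $u=(\phi,\zeta,u_n)$ be an $n$-chart on $4B$ with $N_{4B}(u)\le\eps$. Put $r=r_B$. If $0\le\psi\le1$ is $C/r$-Lipschitz and supported in $2B$, then
$$\Big|\KK_\zeta(\psi)-\int\psi\dd\nu_u\Big|\lesssim r^{n-2}\big(W_{4B}(u)+r^2\big).$$
\end{lem}
\begin{proof}
We sum over $i,j\le n-2$ and $\alpha\in\{n-1,n\}$. Put
$$\beta=h_{n-1,n}\nabla u_{n-1}\wedge\nabla u_n+h_{i\alpha}\nabla u_i\wedge\nabla u_\alpha .$$
The field $\mathcal R=\mathcal C_\xi-\frac12\nabla\tr h-\dive\beta$ is linear in the $\Gamma^a_{bc}$, with coefficients that are smooth functions of $G(u)$. When $G(u)=I$, the components of $\mathcal C_\xi$ along $\nabla u_i$, $\nabla u_{n-1}$ and $\nabla u_n$ are
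$$\Gamma^j_{ji}-\Gamma^i_{\alpha\alpha},\qquad2\Gamma^i_{i,n-1}-2\Gamma^{n-1}_{nn},\qquad2\Gamma^i_{in}+2\Gamma^{n-1}_{n-1,n}.$$
Using $\nabla u_c\cdot\nabla h_{ab}=\Gamma^a_{bc}+\Gamma^b_{ac}$ and $\tr\Hess u_a=0$, one finds the same three expressions for $\frac12\nabla\tr h+\dive\beta$. Hence
$$|\mathcal R|\lesssim|h|\,|\Hess u|\,(\det G(u))^{-C(n)}\qquad\text{on }2B.$$
By H\"older's inequality, \eqref{poinc} and Lemma \ref{transf} ii), $\int|\nabla\psi||\mathcal R|\lesssim r^{n-2}W_{4B}(u)$. Conclude by \eqref{stokes} and \eqref{nu}.
\end{proof}

Put $w_B=\sqrt{\det G_B(\phi)}$ and $\phi^B=G_B(\phi)^{-1/2}\phi$.

\begin{lem}\label{lower}
Let $k\ge6$ and $\eps\le\eps(k)$. Suppose that $8B$ is $\eps$-regular and $N_{8B}(\phi,\zeta)\le\eps$. Then, for $r$ and $\psi$ as in Lemma \ref{linearK},
$$\KK_\zeta(\psi)\ge c\,w_BM(B)\inf_B\psi-Cw_Br^{n-2}\big(W_{4B}(\phi^B)+2^{-4k}E(2^kB)+r^2\big).$$
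\end{lem}
\begin{proof}
By the transformation rules we may assume that $(\phi,\zeta)$ is a chart on $8B$. Let $u$ be given by Lemma \ref{improved} on $8B$, with $k-3$ in place of $k$. By Lemma \ref{linear} i), after a rotation its first $n-1$ components are close to $(\phi,\zeta)$ in $[\,\cdot\,]_{4B}$.

Each tuple $(\phi,(1-s)\zeta+su_{n-1})$ then has $G_{4B}$ close to $I$ and $N_{4B}\lesssim\eps$. By Lemmas \ref{transf} ii) and \ref{homotopy}, we may replace $\zeta$ by $u_{n-1}$. Apply Lemma \ref{linearK} to the Gram--Schmidt normalization $\bar u$ of $(\phi,u_{n-1},u_n)$ on $4B$. It satisfies $W_{4B}(\bar u)\lesssim W_{4B}(\phi)+W_{8B}(u)$ and $\nu_{\bar u}(B)\gtrsim M(B)$.
\end{proof}

\begin{defn}
A ball is \emph{$J$-marked} if it has radius $r_J$, or is a record of larger radius. For a dyadic ball $B_0$, let $F_J(B_0)$ be the supremum of the total weights of separated families of $J$-marked balls that are centred in $B_0$ and have radii at most $r_{B_0}$. Define $F^*_J(B_0)$ in the same way, with centres in $16B_0$ and radii at most $r_{B_0}/2$.

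We say that $(\phi,\zeta,\chi)$ is \emph{adapted} to $B_0$ if, with fixed constants depending on $n,v$:
\begin{itemize}
\item[-] $G_{64B_0}(\phi,\zeta)\approx I$ and $N_{64B_0}(\phi,\zeta)\lesssim e(B_0)$;
\item[-] $0\le\chi\le1$ is $C/r_{B_0}$-Lipschitz and supported in $8B_0$, and $\chi\gtrsim1$ on $4B_0$.
\end{itemize}
\end{defn}

\begin{prop}\label{GB}
For all $t,\eta\in(0,1)$ there are $k,C',\eps$ with the following property. Let $64B_0$ be $\eps$-regular, let $r=r_{B_0}\ge2r_{J-k}$, and let $(\phi,\zeta,\chi)$ be adapted to $B_0$. If $\PP$ is a family as in the definition of $F_J(B_0)$, and $w_B\ge t$ for all $B\in\PP$, then
\begin{equation}\label{GBest}
c\,t\sum_{B\in\PP}M(B)\le\KK_\zeta(\chi)+C'\big(\nu_\phi(64B_0)+r^n\big)+\eta\big(F_J^*(B_0)+F^*_{J-k}(B_0)\big).
\end{equation}
\end{prop}
\begin{proof}
\textbf{Step 1.} By Lemma \ref{transf} i), $N_{8B}(\phi,\zeta)\lesssim e(B)$ for all dyadic balls $B$ centred in $8B_0$ of radius at most $r$. So \eqref{gram} applies to them, and $w_B\lesssim1$. We claim that there is $\lambda_0=\lambda_0(n,v)>0$ such that
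\begin{equation}\label{stop}
\parbox{0.8\textwidth}{if $w_B<2\lambda\le2\lambda_0$, there is a concentric record $\hat B\supset B$ with $r_{\hat B}\le r/8$ and $w_{\hat B}\approx\lambda$.}
\end{equation}
Indeed, the largest concentric dyadic ball of radius at most $r$ with $w<2\lambda$ has $w\approx\lambda$. Enlarge it until it is a record or has radius $r/8$. The time $\tau$ spent in doing so is at most $2\eps$, so $w\approx\lambda$ throughout by \eqref{gram}. As $w\approx1$ at radius $r/8$, a record is met first if $\lambda_0$ is small.

\step2 For $B\in\PP$ take a $C/r_B$-Lipschitz function $0\le\psi_B\le\chi$, supported in $2B$, with $\psi_B\gtrsim1$ on $B$. The supports are disjoint, so $\chi-\sum\psi_B$ is non-negative and $C/r_J$-Lipschitz. Decompose it by a partition of unity subordinate to the doubles of a family $\mathcal Q$ of balls of radius $r_J$, centred at a maximal $r_J$-separated subset of $8B_0$. Apply Lemma \ref{lower} to every piece. The main terms give the left hand side of \eqref{GBest}, and it remains to sum the errors.

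The terms $r_B^n$ add up to at most $Cr^n$. For a record $B\in\PP$ we have $2^{-4k}r_B^{n-2}E(2^kB)\le2^{-3k}M(B)$, which is absorbed if $k$ is large. For the balls of radius $r_J$, the enlargements $2^kB$ split into $C2^{kn}$ separated families. Hence
$$\sum2^{-4k}r_J^{n-2}E(2^kB)\lesssim2^{-2k}F^*_{J-k}(B_0).$$

\step3 Let $s\le\min\{t,\lambda_0\}$. For the balls with $w_B\ge s$ we have $W_{4B}(\phi^B)\le C_sW_{4B}(\phi)$. Let $\mathsf M$ be the maximal function of $|\Hess\phi|^p$ restricted to $64B_0$. Then $r_B^{n-2}W_{4B}(\phi)\lesssim\int_B\mathsf M^{2/p}$. As $p<2$, the maximal theorem shows that these balls contribute at most $C_s\nu_\phi(64B_0)$.

Now consider the $B\in\mathcal Q$ with $\lambda\le w_B<2\lambda$, for a dyadic $\lambda\le s$. Apply Vitali's argument to the records given by \eqref{stop}. If $B$ is centred in $4\hat B$ for a selected $\hat B$, then $G_B(\phi)\lesssim G_{\hat B}(\phi)$ by \eqref{basic}. The determinants are comparable, so the two matrices are comparable. Summing over such $B$,
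$$\sum r_J^{n-2}W_{4B}(\phi^B)\lesssim\int_{8\hat B}|\Hess\phi^{\hat B}|^2\lesssim r_{\hat B}^{n-2}e(\hat B)=M(\hat B).$$
Taking the factor $w_B$ into account, this value of $\lambda$ contributes at most $C\lambda F^*_J(B_0)$. The sum over $\lambda$ is at most $CsF^*_J(B_0)$. Choose $s$ and $2^{-k}$ small in terms of $t$ and $\eta$.
\end{proof}

\subsection{Regular balls}
\begin{thm}\label{regular}
There are $\eps_*,\Lambda_0>0$, depending on $n,v$, such that every dyadic ball with $e(B)\le\eps_*$ satisfies $F_J(B)\le\Lambda_0e(B)r_B^{n-2}$ for all $J$.
\end{thm}
\begin{proof}
The constants will be chosen in the order $t,\eta,\Lambda,\eps$. Let $\Omega=B_R(z)$ be $\eps$-regular, and let $\mathcal B$ be the class of dyadic balls $B_r(x)$ with $\sfd(x,z)+128r\le R$. It suffices to prove that $F_J(B)\le\Lambda e(B)r_B^{n-2}$ on $\mathcal B$. We argue by induction on $J$, the claim being void for small $J$.

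\step1 Let $k_1$ be the integer given by Proposition \ref{GB} for $t,\eta$. If $r_B\le2r_{J-k_1}$, the claim is trivial provided $\Lambda\ge C_{k_1}$. For the other balls, doubling the balls of radius $r_J$ in a family shows that $F_J(B)\lesssim F_{J-1}(B)$. By induction we thus have the preliminary bound
\begin{equation}\label{apriori}
F_{J'}(B)\lesssim\Lambda e(B)r_B^{n-2}\qquad\text{for }B\in\mathcal B\text{ and }J'\le J .
\end{equation}
Fix $B_0\in\mathcal B$ of radius $r=r_{j_0}>2r_{J-k_1}$, and put $M_0=e(B_0)r^{n-2}$. Balls of radius at most $r/2$ centred in $16B_0$ belong to $\mathcal B$. So $F^*_{J'}(B_0)\lesssim\Lambda M_0$ for $J'\le J$.

Let $\PP$ be a family as in the definition of $F_J(B_0)$. For each $B\in\PP$ place the mass $M(B)$ at its centre $x$, and define $J(x)$ by $r_{J(x)}=r_B$. By \eqref{apriori}, the resulting measure $\sigma$ satisfies (H1) and (H2) with constant $C\Lambda$. By regularity it satisfies (H3) with $C\eps$. Proposition \ref{average} gives $\mathcal E(x)\le C_\Lambda\eps$ outside a subfamily of weight at most $M_0/2$.

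\step2 Let $u$ be an $n$-chart on $64B_0$ with $D_{64B_0}(u)\lesssim e(B_0)$. Let $B\in\PP$ have centre $x$, with $\mathcal E(x)\le C_\Lambda\eps$. We claim that $G_B(u)$ has $n-2$ eigenvalues larger than a constant $c$ independent of $\Lambda$.

If $\tau(j_0,J(x))\le10$, this follows from \eqref{gram}. Otherwise, as $\eps$ is small, \eqref{records} provides $i$ with $\tau(j_0,i)\le4$ and $\delta_i\le\mathcal E(x)$, and we have $J(x)-i\ge1/\eps$. By Lemma \ref{contract} with $a=i$, there is an $(n-2)$-dimensional space $V$ on which $g_{J(x)}\ge\frac12g_i>0$.

By \eqref{gram}, $G_{B^{i+1}}(u)\approx I$. Apply Lemma \ref{linear} ii) on $B^{i+1}$ with $\kappa=2^{-m}$, where $m=m(n,v)$ is large. With \eqref{gj}, it gives a linear map $\ell\mapsto a$ on $V$ such that
$$|a|^2\lesssim g_i(\ell),\qquad g_{J(x)}(\ell-a\cdot u)\le g_{i+m+2}(\ell-a\cdot u)\le\tfrac1{10}g_i(\ell).$$
Therefore $g_{J(x)}(a\cdot u)\ge\frac17g_i(\ell)\gtrsim|a|^2$, and the map is injective. The claim follows, since $g_{J(x)}\approx[\,\cdot\,]_B$ on the span of $u$.

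\step3 By Step 2 there is $t=t(n,v)$ such that each of these balls has $w_B\ge t$ for some choice $\phi$ of $n-2$ components of $u$. For each choice, let $\zeta$ be one of the other components and let $\chi$ be a standard cut-off. Lemma \ref{linearK} gives $\KK_\zeta(\chi)\lesssim M_0$. Summing \eqref{GBest} over the $\binom n2$ choices, we get
$$\sum_{B\in\PP}M(B)\le(C_\eta+C\eta\Lambda)M_0 ,$$
with $C$ and $C_\eta$ independent of $\Lambda$. Choose $\eta$ with $C\eta\le\frac12$, then $\Lambda\ge\max\{2C_\eta,C_{k_1}\}$, and finally $\eps$.
\end{proof}

We can now remove the assumption on $w_B$ from Proposition \ref{GB}.

\begin{cor}\label{GB2}
For every $\eta>0$ there are $k,C',\eps$ such that, if $64B_0$ is $\eps$-regular, $r=r_{B_0}\ge2r_{J-k}$ and $(\phi,\zeta,\chi)$ is adapted to $B_0$, then
$$cF_J(B_0)\le\KK_\zeta(\chi)+C'\big(\nu_\phi(64B_0)+r^n\big)+\eta\big(F_J^*(B_0)+F^*_{J-k}(B_0)\big).$$
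\end{cor}
\begin{proof}
Proposition \ref{GB} applies to the balls of a family that have $w_B\ge\lambda_0$. For the others, apply Vitali's argument to the records given by \eqref{stop} with $\lambda=\lambda_0$. The balls assigned to a selected $\hat B$ have total weight at most $F_J(4\hat B)$, which is $\lesssim M(\hat B)$ by Theorem \ref{regular}. Proposition \ref{GB} applies to the selected records, because $w_{\hat B}\approx\lambda_0$.
\end{proof}

\subsection{Singular balls}\label{sec:sing}
\begin{thm}\label{global}
Every separated family of balls of a common dyadic radius $\rho=r_J$, centred in $B_1(o)$, has total weight at most $C$.
\end{thm}
\begin{proof}
Let $\Phi$ be the measure that gives the centre of each ball its weight. Trivially $\Phi(B)\le C_Rr_B^{n-2}$ if $\rho/R\le r_B\le R\rho$. We use small parameters, all but the first dyadic, chosen in the order
$$\eta,\quad c_1,\quad\eps_3,\quad\eps_2,\quad\kappa,\quad\eps_1 .$$
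They depend only on $n,v$. The letter $C'$ denotes constants that may depend on the parameters already chosen.

\step1 We set up an induction on the volume ratio. Consider dyadic balls $B$ of radius $r\in[\rho,\eps_1^2]$ with $2B\subset B_2(o)$. Say that $B$ has \emph{level} $t$ if $\theta(\cdot,r/\eps_1)\ge t$ on $2B$. Let $A(t)<\infty$ be the supremum of $\Phi(B)/r^{n-2}$ over the balls of level $t$. All balls have level $t_0=t_0(n,v)>0$. By Theorem \ref{regular} there is $\delta_0=\delta_0(n,v)>0$ such that $A(t)\le\Lambda_0$ for $t\ge1-\delta_0$. It is therefore enough to prove
\begin{equation}\label{level}
A(t)\le\tfrac12A(t)+C'\big(1+A(t+\eps_1)\big)\qquad\text{for }t_0\le t\le1-\delta_0 .
\end{equation}

Fix $B$ of level $t$ and radius $r$; we may assume $\kappa r\ge\rho$. Put
$$Z_s=\{x\in2B:\theta(x,\eps_1s)<t+\eps_1\},$$
which increases with $s$. A dyadic ball $B'$ of radius $s\in[\rho,r]$ with $2B'\subset2B$ has level $t$. Call it \emph{free} if $2B'\cap Z_s=\emptyset$. Covering a free ball by balls of radius $\eps_1^2s$, we get
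\begin{equation}\label{free}
\Phi(B')\le C'\big(1+A(t+\eps_1)\big)s^{n-2}.
\end{equation}

\step2 On $Z_{\kappa r}$ we have $P(\cdot,4r/\eps_2)\le2\eps_1$. Apply Lemma \ref{cone} in $4\eps_2^{-1}B$. Suppose first that $Z_{\kappa r}$ is covered by $C_{\eps_2}\kappa^{3-n}$ balls of radius $\kappa r$. Cover $B$ with bounded overlap by balls of that radius. Those that are not free contribute at most $C_{\eps_2}\kappa A(t)r^{n-2}$. For small $\kappa$ this gives the bound required in \eqref{level}.

So we may assume that $Z_{\kappa r}\ne\emptyset$ and that there is an $(n-2)$-chart $\phi$ on $4\eps_2^{-1}B$ with energy $D(\phi)\le C'\eps_1$, where $C'$ does not depend on $\eps_1$.

\step3 Let $r_{j_0}=r/\eps_2$. Call $B^j_x$ \emph{good} if $\rho\le r_j\le r$, $x\in Z_{r_j}$, and $g_j\ge(1-\eps_2)g_{j_0}$ on the span of $\phi$. The balls of radius $r$ centred in $Z_r$ are good. Enlarging a good ball, up to radius $r$, keeps it good. By \eqref{gj}, a good ball has $D_{B^i_x}(\phi)\lesssim\eps_2$ and $G_{B^i_x}(\phi)\approx I$ for $j_0<i\le j$. Moreover $\theta(x,\cdot)$ lies in $[t,t+\eps_1]$ on $[\eps_1r_j,r/\eps_1]$.

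By compactness and (c), if $\eps_2$ and $\eps_1$ are small, every good ball $B_s(x)$ has a \emph{model}, in the following sense.
\begin{itemize}
\item[-] $B_{s/\eps_3}(x)$ is $\eps_3s$-close, in the Gromov--Hausdorff sense, to a ball centred on the axis of $\RR^{n-2}\times C_t$. Here $C_t$ is the flat cone of angle $2\pi t$.
\item[-] Volume ratios at radii at least $\eps_3s$ agree with those of the model up to $\eps_3$.
\item[-] $\phi$ is $\eps_3s$-close to an affine function of the factor $\RR^{n-2}$ whose singular values are $\approx1$.
\end{itemize}
The absence of boundary is used here to exclude plane sectors.

Let $\varrho(y)$ be the infimum of $s+\sfd(x,y)$ over the good balls $B_s(x)$. It is $1$-Lipschitz, and $\max\{\rho,\sfd(y,2B)\}\le\varrho(y)\le7r$ on $4B$. For $y\in4B$ and $\varrho(y)\le s\le10r$, there is a good ball of radius $\approx s$ within distance $2s$ of $y$. Hence there is a model at scale $s$ around $y$.

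\step4 Call $B_s(z)$ \emph{singular} if $z\in4B$, $c_1\varrho(z)/2\le s\le r$ and $\theta(z,c_2s)\le1-\delta_0/2$. Here $c_2=c_2(n,v)$ is small. Good balls are singular.

Let two disjoint singular balls have centres $z,z'$ at distance $d$. Then $\theta(z,c_2d)$ and $\theta(z',c_2d)$ are at most $1-\delta_0/2$. In the model at scale $\max\{d,\varrho(z)\}\le2d/c_1$, both points are therefore within $Cc_2d$ of the axis. So $|\phi(z)-\phi(z')|\approx d$. Comparing volumes in $\RR^{n-2}$, any disjoint singular balls of radii $s_i\le s$, centred in a ball of radius $s$, satisfy
\begin{equation}\label{pack}
\sum s_i^{n-2}\lesssim s^{n-2}.
\end{equation}

Cover $3B$ by finitely many dyadic balls $B_l=B_{s_l}(y_l)$, with $y_l\in3B$ and $c_1\varrho(y_l)\le s_l<2c_1\varrho(y_l)$, such that the $\frac15B_l$ are disjoint. The balls $256B_l$ have bounded overlap, and if two of them meet, their radii differ by a factor at most $2$. Say that $l$ is \emph{axial} if there is a singular ball $B_{s_l}(z)$ with $\sfd(z,y_l)\le\varrho(y_l)/10$.

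Apply \eqref{pack} to these singular balls, and to the good balls of radius $\approx\varrho(y_l)$ near $y_l$. We obtain
\begin{equation}\label{content}
\sum_{l\text{ axial}}s_l^{n-2}\le C'r^{n-2},\qquad\sum_{l:\ s_l=s}s_l^{n-2}\le C'r^{n-2}\quad\text{for each }s .
\end{equation}
As $s_l\ge c_1\rho$, the balls with $s_l<\rho$ contribute at most $C'r^{n-2}$ to $\Phi(B)$. The free axial balls are controlled by \eqref{free} and \eqref{content}.

\step5 Consider the balls $B_l$ that meet $B$, have $s_l\ge\rho$ and are not free. Choose $x_l\in2B_l\cap Z_{s_l}$, and put $\sigma=\sum s_l^{n-2}\delta_{x_l}$ and $r_{J(x_l)}=s_l$. All active balls have $\theta\le1-\delta_0/2$, hence $e\gtrsim1$. Those of radius at most $r$ are singular. So \eqref{pack} gives (H1) and (H2) with $M_0=r^{n-2}$ and with $\Lambda$ independent of $\eps_1$. By the definition of $Z_s$, (H3) holds with $2\eps_1$.

Since $e\gtrsim1$, we have $j_0^*-j_0\le C$ at every atom. Hence $g_{j_0}-g_{j_0^*}\le C'\eps_1g_{j_0}$ on the span of $\phi$. By Proposition \ref{average} and Lemma \ref{contract}, outside a set of mass $r^{n-2}/2$ we get $g_{J(x_l)}\ge(1-C'\eps_1)g_{j_0}$. For small $\eps_1$ this would make $B_{s_l}(x_l)$ good, which is impossible because $\varrho(x_l)>s_l$. So $\sigma(\X)\le r^{n-2}/2$, and these balls contribute at most $\frac12A(t)r^{n-2}$.

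\step6 It remains to bound the contribution of the non-axial balls. For $J'\le J$ put
$$\mathcal F_{J'}=\sum_{l\text{ non-axial}}F_{J'}(B_l).$$
It suffices to show that $\mathcal F_J\le C'r^{n-2}$. Let $k,\eps$ be given by Corollary \ref{GB2} for $\eta$, with $\eps\le\eps_*$.

If $l$ is non-axial, then in the model at scale $\varrho(y_l)$ the point $y_l$ is at distance at least $\varrho(y_l)/20$ from the axis. So a ball of radius $c\varrho(y_l)$ about it is Euclidean in the model. For small $c_1$ and $\eps_3$, the ball $64B_l$ is thus $\eps$-regular. Also $e(B_l)\gtrsim c_1$, as there is a good ball of radius $\approx\varrho(y_l)$ nearby.

By (c), choose $\zeta_l$ harmonic on $256B_l$ and approximating the first order Taylor polynomial at $y_l$ of the distance from the axis. For small $\eps_3$ and $\eps_2$ we have $G_{64B_l}(\phi,\zeta_l)\approx I$ and $N_{64B_l}(\phi,\zeta_l)\le e(B_l)$.

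Call $l,l'$ \emph{neighbours} if $16B_l$ meets $16B_{l'}$. The axis is the singular set of a model, so the distances from the axis in the two models agree up to an error $o(s_l)$ as $\eps_3\to0$. For non-axial neighbours, Taylor's formula then gives $|\zeta_l-\zeta_{l'}|\lesssim c_1s_l$ on $64B_l$.

Consequently Lemma \ref{transf} ii) applies on $32B_l$ to $(\phi,\zeta)$, for every convex combination $\zeta$ of the $\zeta_{l'}$ with $l'$ a non-axial neighbour of $l$. Let $m\le C$ be the number of these neighbours, and let $\lambda(y)$ be the minimum of $|\Pi\nabla\zeta|(y)$ over all the combinations. Those with $|\Pi\nabla\zeta|(y)\le2\lambda(y)$ form a subset of the simplex of measure $\gtrsim\lambda(y)^m$. Using Lemma \ref{transf} ii) with exponent $q+m$ and Fubini's theorem, we get
\begin{equation}\label{lambda}
\fint_{16B_l}\lambda^{-q}\lesssim1 .
\end{equation}

\step7 Choose $C/s_l$-Lipschitz functions $\chi_l\ge0$ supported in $8B_l$, with $\chi_l\gtrsim1$ on $4B_l$, $\sum\chi_l\le1$, and $\sum\chi_l=1$ on $3B$. Let $\tilde\chi_l$ be a standard cut-off, equal to $1$ on $9B_l$ and supported in $10B_l$. Fix $J'\le J$, let $\mathcal I$ be the set of non-axial $l$ with $s_l\ge2r_{J'-k}$, and put
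$$\chi=\sum_{l\in\mathcal I}\chi_l,\qquad\xi=\sum_{l\in\mathcal I}\tilde\chi_l\,\Pi\nabla\zeta_l .$$
By \eqref{lambda} and Lemma \ref{homotopy}, for $l\in\mathcal I$ we have $\KK_{\zeta_l}(\chi_l)=\KK_\xi(\chi_l)$ and $\int_{8B_l}|\mathcal C_\xi|\lesssim s_l^{n-1}$.

Call $l$ \emph{peripheral} if it has an axial neighbour, or $16B_l\not\subset3B$, or $r_{J'}\le s_l\le4r_{J'-k}$. In the second case $s_l\gtrsim c_1r$. So by \eqref{content} the sum of $s_l^{n-2}$ over the peripheral indices is at most $C'r^{n-2}$. If $l\in\mathcal I$ is not peripheral, then $\chi=1$ on $8B_l$. Therefore
$$\sum_{l\in\mathcal I}\KK_{\zeta_l}(\chi_l)=\KK_\xi(\chi)\le C'r^{n-2}.$$

For non-peripheral $l\in\mathcal I$, the quantities $F^*_{J'}(B_l)$ and $F^*_{J'-k}(B_l)$ are bounded by the sums of $F_{J'}(B_{l'})$ and $F_{J'-k}(B_{l'})$ over the neighbours. For peripheral non-axial $l$, all these quantities are $\lesssim s_l^{n-2}$ by Theorem \ref{regular}. The remaining non-axial indices have $s_l<r_{J'}$, so that $F_{J'}(B_l)=0$. Summing Corollary \ref{GB2} over $\mathcal I$, we obtain
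$$\mathcal F_{J'}\le C'r^{n-2}+C\eta\big(\mathcal F_{J'}+\mathcal F_{J'-k}\big),$$
where $C$ depends only on $n,v$. The numbers $\mathcal F_{J'}$ are finite and vanish for small $J'$. If $C\eta\le\frac14$, it follows that $\mathcal F_J\le C'r^{n-2}$. This proves \eqref{level}.
\end{proof}

\subsection{Ricci tensor}
\begin{proof}[Proof of the main theorem]
\textbf{Step 1.} We show that
\begin{equation}\label{sum}
\sum_je(B^j_x)<\infty\qquad\text{for $|\Ric|$-a.e.\ }x\in B_{1/2}(o).
\end{equation}
Let $\mu$ be the restriction of $|\Ric|$ to a Borel set of finite measure. The Green potential of $\mu$ in a small ball is lower semicontinuous, and its truncation at height $\lambda$ has energy at most $\lambda\mu(\X)$. So it is finite outside a set of zero capacity. As $\mu\ll\capa$, we get
\begin{equation}\label{green}
\sum_jr_j^{2-n}\mu(4B^j_x)<\infty\qquad\text{for $\mu$-a.e.\ }x .
\end{equation}
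Let $S$ be the set of points of $B_{1/2}(o)$ where the series in \eqref{green} converges and the one in \eqref{sum} diverges. Fix $\kappa>0$. Below, $\mu$ is regarded as an outer measure.

Consider first the $x\in S$ with $\inf_jE(B^j_x)\ge1/m$ and with $\mu(4B^j_x)\le\kappa r_j^{n-2}$ for all $j\ge J$. By Theorem \ref{global} they are covered by $Cmr_J^{2-n}$ of the balls $4B^J_x$, so they have measure at most $Cm\kappa$. Letting $J\to\infty$ and $\kappa\to0$, we see that the points of $S$ with $\inf_jE(B^j_x)>0$ are $\mu$-negligible.

The other points of $S$ lie in countably many dyadic balls $B_0$ with $e(B_0)\le\eps_*$. By \eqref{records} and \eqref{green}, each of these points is the centre of arbitrarily small records $B$ with $\mu(4B)\le\kappa M(B)$. Vitali's argument and Theorem \ref{regular} give $\mu(S\cap B_0)\le\kappa\Lambda_0$. Since $\kappa$ is arbitrary and $|\Ric|$ is $\sigma$-finite, \eqref{sum} follows.

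\step2 Let $u$ be an $n$-tuple of harmonic functions. After multiplication by a good cut-off they are test functions, so (d) and \eqref{nu} give
$$\big(\omega|\Ric|+\mathrm g\,\mm\big)(\nabla u_a,\nabla u_a)\le\nu_{u_a}.$$
Consider the set where the quasi-continuous representative of $G(u)$ is at least $cI$. There the $\nabla u_a$ are a basis of the capacitary tangent module, whose dimension is at most $n$. The norm of a non-negative tensor is at most its trace, and $\mm\lesssim\nu_u$ on this set. Hence
\begin{equation}\label{dom}
|\Ric|\lesssim\nu_u\qquad\text{on }\{G(u)\ge cI\}.
\end{equation}

\step3 Fix a small $\eps$, and let $Y_J$ be the set of $x\in B_{1/2}(o)$ with $\sum_{j\ge J}e(B^j_x)\le\eps$. Cover $Y_J$ by the balls $B^{J+1}_z$, where $z$ runs through a maximal $r_{J+1}$-separated subset of $Y_J$. On each $B^J_z$ take an $n$-chart $u$ with $\nu_u(B^J_z)\le2M(B^J_z)$.

For $x\in Y_J\cap B^{J+1}_z$, \eqref{gram} gives $G_{B^j_x}(u)\ge cI$ for all large $j$. Averages of a Sobolev function converge to its quasi-continuous representative outside a set of zero capacity \cite{KL}. So \eqref{dom} applies. The balls $B^J_z$ split into boundedly many separated families, and Theorem \ref{global} gives
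$$|\Ric|(Y_J)\lesssim\sum_zM(B^J_z)\le C .$$
By \eqref{sum}, the sets $Y_J$ increase to a subset of $B_{1/2}(o)$ of full measure. Hence $|\Ric|(B_{1/2}(o))\le C$.
\end{proof}

\end{document}
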